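# Efficient fixed effects testing in mixed models with an unknown random effects distribution

Claude

*Autonomous unpublished manuscript*

**Abstract**

Tests of fixed effects in nonlinear mixed models depend on the distribution of the random effects, which is seldom known. The classical remedy of Kiefer and Wolfowitz maximizes the likelihood over all distributions. Its consistency has been known since 1956, but its limit law has been found only in models with special structure. We derive that law for the logistic random intercept model with fixed cluster size and continuous covariates. The estimator of the fixed effects is root-$N$ consistent for every random effects distribution. Whenever that distribution has infinite support, the estimator is asymptotically normal and semiparametrically efficient, and the likelihood ratio statistic has a chi-squared limit. No density, smoothness or moment is assumed, and no sieve or penalty is used. The same conclusions hold for the Heckman–Singer estimator in censored duration models with bounded frailty. The proofs show that the nonparametric fit lies within $O_P(N^{-1/2})$ of a linear projection of the data.

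## 1 Introduction

Multi-centre trials, longitudinal surveys and studies of unemployment spells share a goal: to decide whether a covariate affects the outcome when units differ in ways that are not recorded. Mixed models represent these differences by a random effect, whose distribution is usually chosen for convenience.

In a linear model this choice need not affect validity. Bradic, Claeskens and Gueuning (2017) use that fact to test a fixed effect without modelling the random effects correctly. They sketch a version for generalized linear mixed models, and leave open both its theory and the question of efficiency. With a nonlinear link, even the marginal mean depends on the whole random effects distribution. A wrong distribution can therefore bias estimates and distort tests (Heagerty and Kurland, 2001; Litière et al., 2007).

The natural response is to let the likelihood choose the distribution. This estimator was proposed by Kiefer and Wolfowitz (1956) and developed by Laird (1978), Heckman and Singer (1984), Follmann and Lambert (1989) and Aitkin (1999). It is consistent for clustered binary data (Butler and Louis, 1997), and is commonly reported with standard errors and likelihood ratio tests. To our knowledge, neither those tests nor a root-$N$ rate have been justified for the logistic mixed model with continuous covariates.

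This paper supplies the justification. The usual likelihood ratio test, with the random effects distribution profiled out, has the nominal asymptotic size and optimal local power. The only requirement on that distribution is that it is not concentrated on finitely many points. The theory covers cluster-level covariates, which conditional logistic regression cannot estimate.

The difficulty is that the maximizing distribution is discrete, so it lies on the boundary of the parameter space. A positivity constraint that acts in a growing number of directions could bias the fixed effects. We prove that the total effect of the constraint stays bounded on the root-$N$ scale.

### 1.1 Related Work

The closest results are those of van der Vaart (1996). He proves efficiency of the estimator in several mixture models, including paired exponential frailties and errors in variables, in which least favourable submodels can be written down. Murphy and van der Vaart (2000) give a general theory of the profile likelihood that takes such submodels as an assumption. In the Rasch model the estimator can be identified with the conditional likelihood estimator (Lindsay et al., 1991). For mixtures without a regression parameter, Lambert and Tierney (1984) and van de Geer (1997) obtain normal limits for suitable functionals. Our treatment of smooth directions by convexity is in their spirit. The passage to all directions is new.

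Other approaches change the procedure or the model. Zhang and Davidian (2001) use a smooth sieve, and van der Vaart (1998, Chapter 25) describes estimators based on an estimated efficient score. Allowing the random effect to depend arbitrarily on the covariates loses the cluster-level coefficients (Chamberlain, 2010; Davezies et al., 2023; Dano et al., 2025). For high-dimensional models with a working covariance, see Li et al. (2022) and Zhou and Zhang (2026).

Three tools come from outside statistics. Lemma 2 is a penalized form of the entropy duality of Byrnes et al. (2001). The first part of Lemma 3 is the displacement argument of Beckermann and Townsend (2017). Its second part adapts an identity from the theory of widths of analytic functions (Fisher and Micchelli, 1980).

## 2 Inference in Mixed Models

We observe $N$ independent and identically distributed clusters $O_i=(y_i,X_i)$. Here $y_i\in\{0,1\}^m$, and $X_i$ is an $m\times d$ matrix with rows $x_{ij}^\top$. Given $X_i$ and a random intercept $b_i$, the responses are independent and

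$$P(y_{ij}=1\mid X_i,b_i)=\Lambda(x_{ij}^\top\theta^*+b_i),\qquad \Lambda(v)=(1+e^{-v})^{-1}.\tag{1}$$

The random intercept is independent of $X_i$. Its law $G^*$ is unknown and absorbs the constant term. The numbers $m$ and $d$ are fixed as $N\to\infty$. Writing $\theta=(\beta,\gamma)$ with $\beta\in\mathbb R^{d_0}$, we test

$$H_0:\beta^*=\beta_0\quad\text{versus}\quad H_1:\beta^*\ne\beta_0 .$$

### 2.1 From the parametric null to a profile likelihood ratio

We work with a general mixture density

$$p_{\theta,G}(o)=\int_{[-1,1]}p_\theta(o\mid t)\,dG(t),\qquad\theta\in\Theta\subset\mathbb R^d,$$

where the dominating measure absorbs the law of the covariates. Model (1) has this form with $t=\tanh(b/2)$. Allowing $b=\pm\infty$ does not change the supremum of its likelihood.

Let $\ell_N(\theta,G)=\sum_i\log p_{\theta,G}(O_i)$ and $\mathrm{pl}_N(\theta)=\sup_G\ell_N(\theta,G)$, where $G$ ranges over all probability measures. We write $(\hat\theta,\hat G)$ for any estimator that maximizes $\ell_N$ up to $o_P(1)$. The test statistic is

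$$\mathrm{LR}_N=2\Big\{\sup_{\theta\in\Theta}\mathrm{pl}_N(\theta)-\sup_{\theta\in\Theta:\,\beta=\beta_0}\mathrm{pl}_N(\theta)\Big\}.$$

### 2.2 The efficient score

Let $P$ be the true law and $p^*$ its density. For functions, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(P)$, and $\mathbb G_Nf=N^{-1/2}\sum_i\{f(O_i)-Pf\}$. Define

$$k_\theta(o,t)=\frac{p_\theta(o\mid t)}{p^*(o)},\qquad A\mu=\int k_{\theta^*}(\cdot,t)\,d\mu(t),\qquad \dot A\mu=\int\partial_\theta k_{\theta^*}(\cdot,t)\,d\mu(t).$$

Let $\mathcal H$ be the closed linear span of the functions $A(G-G^*)$. The score for $\theta$ is $\dot\ell=\dot AG^*$, and $u$ denotes its coordinatewise projection on $\mathcal H$. Put

$$\tilde\ell=\dot\ell-u,\qquad \tilde I=P\tilde\ell\tilde\ell^\top .$$

If $G^*$ has infinite support, $\mathcal H$ is the nuisance tangent space (Section A.3). In that case $\tilde\ell$ and $\tilde I$ are the efficient score and the efficient information.

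## 3 Asymptotic Theory for Mixed Models

**Theorem 1.** *Consider model (1) with $m\ge2$, bounded covariates, and a compact $\Theta$ containing $\theta^*$ in its interior. Suppose that*

*(i) for some $j$, the law of $x_j^\top\theta^*$ has a nonzero absolutely continuous part;*

*(ii) there is no $h\neq0$ such that $Xh=c(X\theta^*)\mathbf 1_m$ almost surely for some scalar function $c$.*

*Then $\tilde I$ is nonsingular and $\sqrt N(\hat\theta-\theta^*)=O_P(1)$ for every distribution $G^*$ on $\mathbb R$. If $G^*$ has infinite support, then*

$$\sqrt N(\hat\theta-\theta^*)\xrightarrow{d}\mathcal N(0,\tilde I^{-1}),\qquad\text{and}\qquad \mathrm{LR}_N\xrightarrow{d}\chi^2_{d_0}\ \text{ under }H_0 .$$

Assumption (ii) holds if $\mathbb E[(x_1-x_2)(x_1-x_2)^\top]$ is nonsingular. It continues to hold after a binary cluster-level treatment is added, provided the laws of $X\theta^*$ in the two arms are not mutually singular.

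Theorem 1 follows from general results that use three conditions.

**Condition 1.** The set $\Theta$ is compact with $\theta^*$ in its interior, and $p^*>0$. The map $(\theta,t)\mapsto k_\theta(o,t)$ extends to a bounded holomorphic function on a complex neighbourhood of $\Theta\times[-1,1]$. The neighbourhood and the bound do not depend on $o$.

**Condition 2.** (a) The equality $p_{\theta,G}=p^*$ a.e. implies $\theta=\theta^*$, and $\tilde I$ is nonsingular. (b) For some $C$ and $\kappa\in(0,1]$, and all $\mu=G-G^*$,

$$\|A\mu\|_\infty+\|\dot A\mu\|_\infty\le C\|A\mu\|^\kappa .$$

**Condition 3.** Let $k^{[l]}$ be the $l$-th Taylor coefficient of $t\mapsto k_{\theta^*}(\cdot,t)$ at zero. There are $C$ and $\rho\in(0,1)$ such that, for all $n\geq0$ and all finitely supported real sequences $(c_l)$,

$$\Big\|\sum_{l\ge1}c_lk^{[l+n]}\Big\|\le C\rho^n\Big\|\sum_{l\ge1}c_lk^{[l]}\Big\| .$$

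### 3.1 Theoretical background

Analytic mixtures can be estimated at the parametric rate up to logarithmic factors (Ghosal and van der Vaart, 2001). That rate would suffice if $u$ were the score of a bounded perturbation of $G^*$. But $A$ is a strongly smoothing operator, and $u$ is only known to be a limit of such scores, with no rate of approximation. A slowly vanishing approximation error, multiplied by a logarithm, need not be small. The next theorem removes the logarithm.

### 3.2 Estimation properties

Consider the convex set and the quadratic criterion

$$\mathcal K_N=\{\sqrt NA(G-G^*):G\text{ a probability measure}\},\qquad Q_N(g)=\mathbb G_Ng-\tfrac12\|g\|^2 .$$

Let $\hat g$ maximize $Q_N$ over $\mathcal K_N$. It exists by weak compactness of the set of probability measures. Define the residual

$$R_N(w)=\mathbb G_Nw-\langle\hat g,w\rangle,\qquad w\in\mathcal H .$$

**Theorem 2.** *Assume Conditions 1 and 3. For each $\varepsilon>0$ there is an $M$, depending only on $\varepsilon$ and the constants in Condition 3, with the following property. For every $N$ there are non-random orthonormal functions $\phi_1,\dots,\phi_J\in\mathcal H$ such that*

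$$P\Big(\Big\|\hat g-\sum_{j\le J}(\mathbb G_N\phi_j)\phi_j\Big\|>M\Big)\le\varepsilon .\tag{2}$$

*Moreover,*

$$P\big(|R_N(w)|>M\|w\|\big)\le\varepsilon\quad\text{for every }N\text{ and every }w\in\mathcal H .\tag{3}$$

The dimension $J$ may grow with $N$, while the error in (2) stays bounded.

**Theorem 3.** *Under Conditions 1–3, $\sqrt N(\hat\theta-\theta^*)=O_P(1)$. If $G^*$ has infinite support, then*

$$\sqrt N(\hat\theta-\theta^*)=\tilde I^{-1}\mathbb G_N\tilde\ell+o_P(1).\tag{4}$$

*In that case, with $\Pi$ the projection on $\mathrm{span}(\dot\ell)+\mathcal H$, every $w\in L^2(P)$ satisfies*

$$\sqrt N\,(P_{\hat\theta,\hat G}\,w-Pw)=\mathbb G_N(\Pi w)+o_P(1).\tag{5}$$

### 3.3 Testing properties

**Theorem 4.** *Assume Conditions 1–3.*

*(a) Size. Under $H_0$, $\mathrm{LR}_N=O_P(1)$. If $G^*$ has infinite support, then $\mathrm{LR}_N\xrightarrow{d}\chi^2_{d_0}$ under $H_0$, and for every random sequence $h_N=O_P(1)$,*

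$$\mathrm{pl}_N(\theta^*+h_N/\sqrt N)-\mathrm{pl}_N(\theta^*)=h_N^\top\mathbb G_N\tilde\ell-\tfrac12h_N^\top\tilde Ih_N+o_P(1).\tag{6}$$

*(b) Power. Let $\beta^*=\beta_0$ and let $G^*$ have infinite support. Under the alternatives $(\theta^*+h/\sqrt N,G^*)$, the statistic $\mathrm{LR}_N$ converges to a noncentral $\chi^2_{d_0}$ law with parameter*

$$h_\beta^\top\{(\tilde I^{-1})_{\beta\beta}\}^{-1}h_\beta .$$

For scalar $\beta$, the signed root of $\mathrm{LR}_N$ attains the semiparametric power envelope (van der Vaart, 1998, Section 25.6). Expansion (6) also justifies standard errors computed from second differences of the profile likelihood with steps of order $N^{-1/2}$.

## 4 Further explorations

### 4.1 The Heckman–Singer estimator

Suppose that a duration has hazard $\nu\exp\{x(y)^\top\theta^*\}$ at time $y$. The covariate path $x(\cdot)$ is bounded and may include indicators for a piecewise constant baseline hazard. The duration is censored at a bounded positive time $c$. The frailty $\nu$ is independent of $(x(\cdot),c)$, and its law $G^*\ne\delta_0$ lies on a known interval $[0,\bar\nu]$. The likelihood is maximized over all laws on that interval. Put

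$$\sigma_\theta(y)=\int_0^y e^{x(s)^\top\theta}ds,\qquad\sigma^*=\sigma_{\theta^*}.$$

**Theorem 5.** *Let $\Theta$ be compact with $\theta^*$ in its interior. Suppose there is no $h\neq0$ such that $x(y)^\top h$ equals a fixed function of $\sigma^*(y)$, almost surely and for almost every $y<c$. Then Conditions 1–3 hold, and so do the conclusions of Theorems 3 and 4.*

The hypothesis holds, for example, for time-invariant covariates with a nonsingular covariance matrix, because the ranges of $\sigma^*$ for any two subjects overlap near zero. A restriction of this kind is needed, since the information is singular for a Weibull baseline of unknown shape (Hahn, 1994; Ridder and Woutersen, 2003).

### 4.2 Finitely supported random effects

Infinite support is exactly the condition under which the whole fitted distribution has the efficient expansion.

**Proposition 1.** *Assume Conditions 1–3 and $\dim\mathcal H=\infty$. If $G^*$ has finite support, then (5) fails for some $w\in L^2(P)$.*

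## 5 Discussion

In the logistic mixed model, the ordinary likelihood ratio test remains valid and efficient when the random effects distribution is left unspecified. It needs no working distribution or tuning parameter.

The results have several limits:

- The number of fixed effects is held fixed, so the sparse high-dimensional regime of Bradic et al. (2017) is not treated.
- The random effect is scalar and independent of the covariates.
- We have not verified Condition 3 for the probit link, and Poisson and Gaussian responses violate the bound in Condition 1.
- For finitely supported $G^*$ we prove only the root-$N$ rate and tightness of the test statistic. We do not claim that the chi-squared approximation is uniform near such distributions.

# A Proofs of the main results

The lemmas used here are proved in Section B. The letters $C$ and $c$ denote positive constants that may change from line to line.

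### A.1 Proof of Theorem 1

By Theorems 3 and 4 it suffices to check the three conditions. Write $v=X\theta^*$.

*Condition 1.* With $\tau_j=\tanh(x_j^\top\theta/2)$ and $\epsilon_j=2y_j-1$,

$$p_\theta(y\mid X,t)=\prod_{j=1}^m\frac{(1+\epsilon_j\tau_j)(1+\epsilon_jt)}{2(1+\tau_jt)}.\tag{7}$$

We have $|\tau_j|\le\bar\tau<1$, and $p^*$ is bounded away from zero. Condition 1 follows.

*Condition 3.* Take $\theta=\theta^*$. The polynomials $(1+t)^s(1-t)^{m-s}$, $0\le s\le m$, span all polynomials of degree at most $m$. Hence the $2^m$ functions (7) span the space of ratios $\pi(t)/\prod_j(1+\tau_jt)$ with $\deg\pi\le m$. A basis of this space is

$$t^j\Big/\prod_{i\le j}(1+\tau_it),\qquad j=0,\dots,m .$$

These are the coordinates of $(\mathrm{Id}-tW)^{-1}e_0$, where $e_0=(1,0,\dots,0)^\top$ and $W$ is lower bidiagonal with diagonal $(0,-\tau_1,\dots,-\tau_m)$ and ones below it.

The vector of probabilities (7) therefore equals $\Gamma(\mathrm{Id}-tW)^{-1}e_0$ for a matrix $\Gamma$ of full column rank. Comparing the first $m+1$ Taylor coefficients shows that $\Gamma$ is continuous in $\tau$. By compactness its singular values are bounded above and away from zero. Since $k^{[l]}=(\Gamma W^le_0)_y/p^*$,

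$$\Big\|\sum_lc_lk^{[l]}\Big\|^2\asymp\mathbb E\Big\|\sum_lc_lW^le_0\Big\|_2^2 .$$

For $\rho\in(\bar\tau,1)$ the resolvent of $W$ is uniformly bounded on the circle of radius $\rho$. Thus $\|W^n\|\le C\rho^n$, which gives Condition 3.

*Condition 2(b).* For $\mu=G-G^*$ let $H(a)=\int\Lambda(a+b)\,d\mu(b)$. This function is holomorphic and bounded by 2 on $|\mathrm{Im}\,a|<\pi/2$. Since $H(v_j)=\mathbb E[y_jA\mu\mid X]$, we have $\mathbb EH(v_j)^2\le\|A\mu\|^2$.

By (i), the law of some $v_j$ dominates a multiple of Lebesgue measure on a set of positive length. Lemma 6 shows that $H$ and its first $m$ derivatives are $O(\|A\mu\|^\kappa)$ on any fixed compact interval.

For real $a_1,\dots,a_n$, possibly repeated, put $z_i=e^{a_i}$. The divided difference of $z\mapsto\Lambda(\log z+b)/z=e^b/(1+ze^b)$ at $z_1,\dots,z_n$ equals

$$(-1)^{n-1}\prod_{i}\Lambda(a_i+b)/z_i .$$

Integrating in $\mu$ gives a divided difference of $H(\log z)/z$. Hence $\int\prod_{i\le n}\Lambda(a_i+b)\,d\mu=O(\|A\mu\|^\kappa)$ for $n\le m+1$ and bounded $a_i$. The probabilities (7) and their $\theta$-derivatives are polynomials of degree at most $m+1$ in the $\Lambda(v_j+b)$, with bounded coefficients. Since $\mu$ has mass zero, Condition 2(b) follows.

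*Condition 2(a).* Suppose $p_{\theta,G}=p^*$ and put $h=\theta-\theta^*$. The probabilities of a single success at position $i$ and at position $j$ have ratio $\exp\{(x_i-x_j)^\top\theta\}$. Hence $Xh=c(X)\mathbf 1_m$. Those probabilities are positive, so $G$ charges $\mathbb R$, and $a\mapsto\int\Lambda(a+b)\,dG$ is strictly increasing. Equality of $P(y_1=1\mid X)$ under the two laws then makes $c(X)$ a function of $v_1$. By (ii), $h=0$.

Next suppose $h^\top\dot\ell\in\mathcal H$. Every element of $\mathcal H$ is a function of $(\sum_jy_j,v)$. Also, $h^\top\dot\ell$ is $y^\top Xh$ plus a function of $(\sum_jy_j,X)$. Comparing single successes again gives $Xh=c(X)\mathbf 1_m$. At $y=\mathbf 1_m$, the score $h^\top\dot\ell$ is then $c(X)$ times a strictly positive function of $v$. So $c(X)$ is a function of $v$ and $h=0$. Thus $\tilde I$ is nonsingular. ∎

### A.2 Proof of Theorem 2

Take $\lambda,\eta,G_1$ from Lemma 2, and $D$ and $(s_j,\psi_j,\phi_j)$ from Lemma 3. Fix $K\ge1$ and put

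$$J=\#\{j:\sqrt Ns_j\ge K\},\qquad\xi_j=\mathbb G_N\phi_j,\qquad\xi=\sum_{j\le J}\xi_j\phi_j .$$

Note that $\mathbb E\xi_j^2\le1$.

*A feasible point near $\xi$.* Let $\varphi=2N^{-1/2}\sum_{j\le J}\xi_j\psi_j/s_j$. By Lemma 3,

$$\mathbb E\|\varphi\|_\infty\le CK^{-1}\sum_{j\le J}\rho^{J-j}\le C/K .$$

We work on the event $\|\varphi\|_\infty\le1$, which has probability at least $1-C/K$. The measure $\mathrm{Re}(D\varphi)\,d\bar\omega$ is even and has mass zero. Its absolute value is at most $d\bar\omega/\lambda=G_1$. Hence

$$G^\circ=G_1+\mathrm{Re}(D\varphi)\,d\bar\omega$$

is a probability measure with $G^\circ\le2G_1$. The power series attached to $G^\circ-G_1$ is $D\varphi/2$. By (11), the point of $\mathcal K_N$ corresponding to $G^\circ$ is

$$g^\circ=g_1+\xi,\qquad g_1=\sqrt NA(G_1-G^*),\qquad\|g_1\|\le1 .$$

*The remaining directions.* Write $x=\hat g-g^\circ=\sqrt NA\mu$, where $\mu=G-G^\circ$ for a probability measure $G$. By (12) and Lemma 2,

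$$\int\lambda\,d|\mu|\le2\int\lambda\,dG^\circ+\langle\eta,A\mu\rangle\le4+\|x\| .$$

For $i>J$, Lemma 3 gives $\sqrt Ns_i\le CK\rho^{i-J}$. Lemma 4 then yields

$$|\langle x,\phi_i\rangle|\le C\sqrt K\rho^{(i-J)/2}(1+\|x\|).\tag{8}$$

Almost surely, $\mathbb G_N(A\mu)=\sum_i\langle A\mu,\phi_i\rangle\xi_i$ for all $\mu$ of mass zero at once. Indeed, this holds almost surely for $\mu=\delta_t-\delta_0$ with $t$ rational. By Lemmas 3 and 4 the series converges uniformly in $t$. The identity thus extends to all $t$ by continuity, and to all $\mu$ by integration.

Since $Q_N(\hat g)\ge Q_N(g^\circ)$,

$$\tfrac12\|x\|^2\le\mathbb G_Nx-\langle\xi+g_1,x\rangle\le\|x\|+\sum_{i>J}|\langle x,\phi_i\rangle||\xi_i| .$$

Let $Y=\sum_{i>J}\rho^{(i-J)/2}|\xi_i|$, so that $\mathbb EY\le C$. By (8), $\|x\|\le C(1+\sqrt KY)$. As $\|\hat g-\xi\|\le1+\|x\|$, choosing first $K$ and then $M$ large proves (2).

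Finally, if $\Pi_J$ is the projection on $\mathrm{span}(\phi_1,\dots,\phi_J)$, then

$$R_N(w)=\mathbb G_N(w-\Pi_Jw)-\langle\hat g-\xi,w\rangle .$$

Chebyshev's inequality and (2), applied with $\varepsilon/2$, give (3) after enlarging $M$. ∎

### A.3 Proof of Theorems 3 and 4

Write $L_N(\theta,G)=\ell_N(\theta,G)-\ell_N(\theta^*,G^*)$ and $a_N=(\log N)^{d+2}$. We use the local coordinates

$$h=\sqrt N(\theta-\theta^*),\qquad g=\sqrt NA(G-G^*).$$

Optimality of $\hat g$ on a convex set gives

$$R_N(g-\hat g)\le0\quad\text{for all }g\in\mathcal K_N .\tag{9}$$

Since $0\in\mathcal K_N$, Lemma 5(ii) gives $\|\hat g\|\le Ca_N$ and $0\le R_N(\hat g)\le Ca_N^2$ with probability tending to one.

Put $Z_N=\mathbb G_N\tilde\ell+R_N(u)$ and

$$\Delta_N(h,g)=-R_N(g-\hat g)+\tfrac12\|h^\top u+g-\hat g\|^2\ge0 .$$

Expand $Q_N$ around $\hat g$, use $\tilde\ell\perp\mathcal H$, and apply Lemma 5(iii). Uniformly on $\|h\|+\|g\|\le Ca_N$, we obtain

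$$L_N(\theta,G)=Q_N(\hat g)+h^\top Z_N-\tfrac12h^\top\tilde Ih-\Delta_N(h,g)+o_P(1).\tag{10}$$

*Arbitrary $G^*$.* By (3), $Z_N=O_P(1)$. Lemma 5(i) shows that (10) applies to $(\hat\theta,\hat G)$, whose local coordinates we denote by $(\hat h,\check g)$. Comparison with the point $(0,\hat g)$ gives

$$\hat h^\top Z_N-\tfrac12\hat h^\top\tilde I\hat h\ge-o_P(1),$$

so $\hat h=O_P(1)$. Under $H_0$ the same argument applies to the restricted maximizer, and

$$0\le\mathrm{LR}_N\le Z_N^\top\tilde I^{-1}Z_N+o_P(1).$$

From now on let $G^*$ have infinite support.

*The residual vanishes.* Let $\mathcal D$ consist of the functions $A(aG^*)$ with $a$ bounded and $\int a\,dG^*=0$. If $w\perp\mathcal D$, then the analytic function $t\mapsto\langle w,k_{\theta^*}(\cdot,t)\rangle$ is constant on the support of $G^*$. That support has an accumulation point in $[-1,1]$, so the function is constant and $w\perp\mathcal H$. Hence $\mathcal D$ is dense in $\mathcal H$.

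For $w\in\mathcal D$ there is a $c>0$ with $\pm c\sqrt Nw\in\mathcal K_N$. By (9),

$$|R_N(w)|\le R_N(\hat g)/(c\sqrt N)=o_P(1).$$

The uniform bound (3) extends this to every $w\in\mathcal H$. In particular $Z_N=\mathbb G_N\tilde\ell+o_P(1)$.

*The term $\Delta_N$ can be made negligible.* Let $h_N=O_P(1)$ and $\delta>0$. Choose $u'\in\mathcal D^d$ with $\|u-u'\|\le\delta$. There is a $c>0$ such that $\sqrt Nv^\top u'\in\mathcal K_N$ whenever $\|v\|\le c$. Put $\epsilon=\|h_N\|/(c\sqrt N)$. By convexity, with probability tending to one,

$$g=(1-\epsilon)\hat g-h_N^\top u'\in\mathcal K_N\qquad\text{and}\qquad\|g\|\le Ca_N .$$

At this point,

$$\Delta_N(h_N,g)\le\epsilon R_N(\hat g)+|h_N^\top R_N(u')|+\tfrac12\big(\delta\|h_N\|+\epsilon\|\hat g\|\big)^2=\tfrac12\delta^2\|h_N\|^2+o_P(1).$$

Since $\delta$ is arbitrary, (10) gives the lower bound in

$$\sup_GL_N(\theta^*+h_N/\sqrt N,G)=Q_N(\hat g)+h_N^\top\mathbb G_N\tilde\ell-\tfrac12h_N^\top\tilde Ih_N+o_P(1).$$

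The upper bound follows from Lemma 5(i), (10) and $\Delta_N\ge0$. This proves (6).

*Conclusion.* Let $\bar h=\tilde I^{-1}\mathbb G_N\tilde\ell$. Comparing (10) at the estimator with the profile likelihood at $\bar h$ gives

$$\tfrac12(\hat h-\bar h)^\top\tilde I(\hat h-\bar h)+\Delta_N(\hat h,\check g)=o_P(1).$$

This proves (4), and also $\|\hat h^\top u+\check g-\hat g\|=o_P(1)$. By Lemma 5(iii),

$$\sqrt N(p_{\hat\theta,\hat G}/p^*-1)=\bar h^\top\tilde\ell+\hat g+o_P(1)\quad\text{in }L^2(P).$$

Take the inner product with $w$. Since $R_N$ vanishes in probability at the projection of $w$ on $\mathcal H$, we obtain (5).

Under $H_0$, maximizing (6) with and without the restriction gives

$$\mathrm{LR}_N=\bar h_\beta^\top\{(\tilde I^{-1})_{\beta\beta}\}^{-1}\bar h_\beta+o_P(1),$$

which has the $\chi^2_{d_0}$ limit. Lemma 5(iii) at $G=G^*$ gives local asymptotic normality. Since $P\tilde\ell\dot\ell^\top=\tilde I$, Le Cam's third lemma shows that $\bar h\xrightarrow{d}\mathcal N(h,\tilde I^{-1})$ under the local alternatives. This proves Theorem 4(b). ∎

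### A.4 Proof of Theorem 5

Let $Y$ be the observed time and $\delta$ the event indicator. The conditional density is

$$\{\nu e^{x(Y)^\top\theta}\}^\delta e^{-\nu\sigma_\theta(Y)} .$$

Put $\nu=a(1+t)$ with $a=\bar\nu/2$. Let $\mathcal L_\mu(\sigma)=\int e^{-\sigma\nu}d\mu$ and $\mathcal L^*=\mathcal L_{G^*}$. The variable $S=\sigma^*(c)$ is bounded. On bounded intervals, $\mathcal L^*$ and $-\mathcal L^{*\prime}$ are bounded above and away from zero. This gives Condition 1.

*Condition 3.* With $\pi(\sigma)=\sum_{l\ge1}c_l(-a\sigma)^l/l!$,

$$\sum_lc_lk^{[l]}=\frac{\partial_\sigma^\delta(e^{-a\sigma}\pi)}{\partial_\sigma^\delta\mathcal L^*}\bigg|_{\sigma=\sigma^*(Y)} .$$

Given $(x(\cdot),c)$, its second moment is

$$\int_0^S\frac{\{(e^{-a\sigma}\pi)'\}^2}{|\mathcal L^{*\prime}|}\,d\sigma+\frac{e^{-2aS}\pi(S)^2}{\mathcal L^*(S)}\asymp\int_0^S\pi'(\sigma)^2d\sigma .$$

The equivalence uses $\pi(0)=0$ and the bound on $S$. Shifting the indices by $n$ replaces $\pi'$ by $(-a)^n$ times its $n$-fold integral from zero. On $L^2[0,S]$ this operation has norm at most $(aS)^n/n!$, which gives Condition 3.

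*Condition 2(b).* Let $\mu=G-G^*$, and choose $\sigma_0>0$ with $P(S>\sigma_0)>0$. Then $\int_0^{\sigma_0}(\mathcal L_\mu')^2\le C\|A\mu\|^2$. By Lemma 6 and $\mathcal L_\mu(0)=0$, the functions $\mathcal L_\mu,\mathcal L_\mu',\mathcal L_\mu''$ are $O(\|A\mu\|^\kappa)$ on bounded intervals. Both $A\mu$ and $\dot A\mu$ are bounded linear combinations of them.

*Condition 2(a).* If $p_{\theta,G}=p^*$, then $\mathcal L_G(\sigma_\theta(y))=\mathcal L^*(\sigma^*(y))$ for $y\le c$. Thus $G\ne\delta_0$, and $\sigma_\theta(y)$ is a fixed smooth function of $\sigma^*(y)$. Differentiation shows that $x(y)^\top(\theta-\theta^*)$ is a function of $\sigma^*(y)$. Hence $\theta=\theta^*$.

If $h^\top\dot\ell\in\mathcal H$, then on $\{\delta=1\}$ it equals $\chi(\sigma^*(Y))$ for some function $\chi$. Integrating against the conditional density over $[0,y]$ gives

$$\mathcal L^{*\prime}(\sigma^*(y))\int_0^yx(s)^\top h\,d\sigma^*(s)=\int_0^{\sigma^*(y)}\chi\,\mathcal L^{*\prime}\,d\sigma .$$

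Divide by $\mathcal L^{*\prime}(\sigma^*(y))$ and differentiate. This shows that $x(y)^\top h$ is a function of $\sigma^*(y)$, so $h=0$. ∎

### A.5 Proof of Proposition 1

We first show that the functions $\lambda_{c,\eta}$ of (12), viewed as functions of $t$, are dense in $C^2[-1,1]$. Suppose a continuous linear functional annihilates them. It vanishes on constants, and its values $f_l$ on the Chebyshev polynomials grow polynomially and satisfy $\mathsf Af=0$.

If $f\ne0$, factor $f(z)/z=\pi(z)q(z)$, with $\pi$ a real polynomial and $q$ free of zeros on $|z|\le\rho$. Then $\pi(T)\Phi=0$, which makes $\mathcal H$ finite-dimensional. Hence $f=0$, and the functional is zero.

Let $t_1,\dots,t_n$ be the atoms of $G^*$. A dense subspace meets a closed subspace of finite codimension in a dense set. So some $\lambda_{c,\eta}$ has double zeros at the $t_j$ and is close enough to $\prod_j(t-t_j)^2$ in $C^2$ to be nonnegative and nonconstant. Then $\eta\neq0$ and $\langle\eta,g\rangle\ge0$ on $\mathcal K_N$.

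Put $w=\eta-\tilde\ell^\top\tilde I^{-1}\langle\dot\ell,\eta\rangle$. Then $w\perp\dot\ell$ and $\Pi w=w\neq0$. By Lemma 5, the left side of (5) equals $\langle\eta,\check g\rangle+o_P(1)\ge o_P(1)$. The right side has a nondegenerate centred normal limit, so (5) fails. ∎

# B Auxiliary proofs and statements

Lemmas 1–4 assume Conditions 1 and 3. Their constants depend only on the constants in Condition 3.

Through $t=\cos\omega$ we identify measures on $[-1,1]$ with even measures on the unit circle. Write $z=e^{i\omega}$ on the circle, $d\bar\omega=d\omega/2\pi$, and

$$\hat\mu_l=\int\cos(l\omega)\,d\mu,\qquad f_\mu(z)=\sum_{l\ge1}\hat\mu_lz^l .$$

We use three classical facts about Hardy spaces (Duren, 1970, Chapters 2–4).

- **(H1)** For a finite measure $\mu$, $f_\mu\in H^{1/2}$ and $\int|f_\mu|^{1/2}d\bar\omega\le C(\int d|\mu|)^{1/2}$.
- **(H2)** A function in $H^{1/2}$ whose boundary values are bounded by one is bounded by one in the disc.
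- **(H3)** If $\log w$ is integrable, there is a zero-free holomorphic function $E$, called outer, such that $\log|E|$ is the Poisson integral of $\log w$. If $w$ is even, $E$ can be taken to have real coefficients.

**Lemma 1.** *There are $\Phi\in\mathcal H$ and an operator $T$ on $\mathcal H$, with $\|T^n\|\le C\rho^n$, such that every $\mu$ of mass zero satisfies*

$$A\mu=\mathsf Af_\mu,\qquad\text{where}\quad\mathsf A\Big(\sum_{l\ge1}f_lz^l\Big)=\sum_{l\ge1}f_lT^{l-1}\Phi .\tag{11}$$

*Proof.* By Condition 3, the rule $Uk^{[l]}=k^{[l+1]}$ defines an operator with $\|U^n\|\le C\rho^n$ on the closed span of the $k^{[l]}$, $l\ge1$. By analytic continuation, for $t\in[-1,1]$,

$$k_{\theta^*}(\cdot,t)=k_{\theta^*}(\cdot,0)+t(\mathrm{Id}-tU)^{-1}k^{[1]} .$$

Each $k^{[l]}$ is also a limit of finite differences in $t$, so that span is $\mathcal H$.

The function $\zeta(s)=s/(1+\sqrt{1-s^2})$ maps the unit disc into itself and satisfies $s=2\zeta/(1+\zeta^2)$. Put $T=\zeta(U)$. The Taylor coefficients of $\zeta^n$ are bounded by one and vanish below order $n$, so $\|T^n\|\le C\rho^n$. The expansion of the Poisson kernel gives

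$$\frac{\cos\omega}{1-s\cos\omega}=c(s)+\frac{(1+\zeta^2)^2}{1-\zeta^2}\sum_{l\ge1}\zeta^{l-1}\cos(l\omega),$$

with $c(s)$ independent of $\omega$. Hence (11) holds with $\Phi=(\mathrm{Id}+T^2)^2(\mathrm{Id}-T^2)^{-1}k^{[1]}$. ∎

The series $\mathsf Af$ converges for every $f$ that is holomorphic in the disc, has real coefficients and vanishes at zero. For any holomorphic $q$ with real coefficients, $\mathsf A(qf)=q(T)\mathsf Af$.

For $c\in\mathbb R$ and $\eta\in\mathcal H$, define $\lambda_{c,\eta}$ by the first formula below. The second then holds for every $\mu$ of mass zero:

$$\lambda_{c,\eta}(\omega)=c+\sum_{l\ge1}\langle\eta,T^{l-1}\Phi\rangle\cos(l\omega),\qquad\int\lambda_{c,\eta}\,d\mu=\langle\eta,A\mu\rangle .\tag{12}$$

The next lemma replaces $G^*$ by a law with a positive density whose mixture is within $N^{-1/2}$ of the true one.

**Lemma 2.** *For every $N$ there is a strictly positive $\lambda=\lambda_{c,\eta}$ such that $G_1=d\bar\omega/\lambda$ is a probability measure and*

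$$\|\eta\|\le\sqrt N,\qquad\|A(G_1-G^*)\|\le N^{-1/2}.$$

*Proof.* Over all $(c,\eta)$ with $\lambda_{c,\eta}\ge0$, minimize

$$\int\lambda_{c,\eta}\,dG^*+\frac{\|\eta\|^2}{2N}-\int\log\lambda_{c,\eta}\,d\bar\omega .$$

By Jensen's inequality this is at least $c-\log c-C\|\Phi\|\|\eta\|+\|\eta\|^2/(2N)$, so it is coercive. Weak convergence of $(c,\eta)$ implies uniform convergence of $\lambda_{c,\eta}$. Fatou's lemma then gives weak lower semicontinuity, and a minimizer exists.

If the smooth nonnegative minimizer $\lambda$ had a zero, then $\int d\bar\omega/\lambda=\infty$, and a small increase in $c$ would lower the objective. Hence $\lambda>0$. The first-order conditions are

$$\int d\bar\omega/\lambda=1,\qquad\eta=NA(G_1-G^*).$$

By (12), $\|\eta\|^2/N=\int\lambda\,d(G_1-G^*)=1-\int\lambda\,dG^*\le1$. ∎

Let $D$ be the outer function with boundary modulus $1/\lambda$. Both $D$ and $1/D$ are bounded. Let $H_0^2$ be the real Hilbert space of series $\sum_{l\ge1}f_lz^l$ with square-summable real coefficients, and define $\mathsf Bf=\mathsf A(Df)$.

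On $H_0^2$ the operator $\mathsf B$ is compact, and its range is dense in $\mathcal H$. Write its singular value decomposition as

$$\mathsf B\psi_j=s_j\phi_j,\qquad\mathsf B^*\phi_j=s_j\psi_j,\qquad s_1\ge s_2\ge\dots>0 .$$

The $\phi_j$ form a finite or infinite orthonormal basis of $\mathcal H$. These objects depend on $N$ and $G^*$, but the constants in the next two lemmas do not.

**Lemma 3.** *For all $j$ and $n$, $s_{j+n}\le C\rho^ns_j$ and $\|\psi_j\|_\infty\le C$.*

*Proof.* Let $\mathsf S$ be multiplication by $z$, so that $\mathsf B\mathsf S=T\mathsf B$. The operator

$$\mathsf B-T^n\mathsf B\mathsf S^{*n}=\mathsf B(\mathrm{Id}-\mathsf S^n\mathsf S^{*n})$$

has rank at most $n$. Hence $s_{j+n}\le\|T^n\|s_j$. For $n\ge0$,

$$\int z^n|\psi_j|^2d\bar\omega=\langle\mathsf S^n\psi_j,\psi_j\rangle=s_j^{-1}\langle\mathsf B\mathsf S^n\psi_j,\phi_j\rangle=\langle T^n\phi_j,\phi_j\rangle .$$

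Summing the Fourier series of $|\psi_j|^2$ gives $|\psi_j|^2\le1+2\sum_{n\ge1}\|T^n\|$. ∎

**Lemma 4.** *For every $\mu$ of mass zero and every $i$,*

$$\sqrt N\,|\langle A\mu,\phi_i\rangle|\le C(\sqrt Ns_i)^{1/2}\Big\{\int\lambda\,d|\mu|+\sqrt N\|A\mu\|\Big\}.$$

*Proof.* By homogeneity, assume that the braces equal one.

*Step 1: $F=f_\mu/D$ is bounded in $H^{1/2}$.* The Fourier coefficients of $\lambda$ are $\hat\lambda_{\pm l}=\frac12\langle\eta,T^{l-1}\Phi\rangle$ for $l\ge1$. Thus $\lambda$ extends holomorphically to $\rho<|z|<1/\rho$. For $n\ge0$ put

$$b_n=\sum_{l\ge1}\hat\lambda_{n+l}\,\hat\mu_l=\tfrac12\langle\eta,T^nA\mu\rangle .$$

By Lemma 2, $|b_n|\le C\rho^n$. Comparing Laurent coefficients on $\rho<|z|<1$ gives

$$\lambda f_\mu=f_{\lambda\mu}-\sum_{n\ge1}b_nz^n+\sum_{n\ge0}b_nz^{-n}.$$

On the circle, therefore, $|F|=\lambda|f_\mu|\le|f_{\lambda\mu}|+C$ almost everywhere. By (H1), $F\in H^{1/2}$ and $\int|F|^{1/2}d\bar\omega\le C$.

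*Step 2: removing the large values of $F$.* Let $E=\sum_ne_nz^n$ be outer with boundary modulus $\max(1,|F|)$. By Step 1, $\int\log|E|\,d\bar\omega\le C$, so

$$1\le|E(z)|\le\exp\{C/(1-|z|)\}.$$

Cauchy's estimate on $|z|=\rho^{1/4}$ gives $|e_n|\le C\rho^{-n/4}$. The coefficients of $1/E$ are bounded by one, so $\|E(T)^{-1}\|\le C$. By (H2), $F_1=F/E$ satisfies $\|F_1\|_\infty\le1$. We have

$$A\mu=E(T)\mathsf BF_1,\qquad\|\mathsf BF_1\|\le C\|A\mu\|\le CN^{-1/2}.$$

*Step 3: two bounds.* The number $|\langle T^n\mathsf BF_1,\phi_i\rangle|$ is at most $C\rho^nN^{-1/2}$. It also equals $s_i|\langle z^nF_1,\psi_i\rangle|$, which is at most $s_i$. Using the geometric mean of these bounds,

$$\sqrt N\,|\langle A\mu,\phi_i\rangle|\le C\sum_{n\ge0}\rho^{-n/4}\rho^{n/2}(\sqrt Ns_i)^{1/2}\le C(\sqrt Ns_i)^{1/2}.\qquad∎$$

**Lemma 5.** *Assume Conditions 1 and 2, and use the notation of Section A.3. There is a constant $C$ such that, on events of probability tending to one:*

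*(i) $L_N(\theta,G)\ge-a_N^2$ implies $\|h\|+\|g\|\le Ca_N$;*

*(ii) $|\mathbb G_Ng|\le a_N\|g\|+1$ for all $g\in\mathcal K_N$;*

*(iii) for each fixed $M$, uniformly on $\|h\|+\|g\|\le Ma_N$,*

$$L_N(\theta,G)=Q_N(h^\top\dot\ell+g)+o(1),\qquad\big\|\sqrt N(p_{\theta,G}/p^*-1)-h^\top\dot\ell-g\big\|_\infty=o(1).$$

*Proof.* Write $r=p_{\theta,G}/p^*-1$. These functions are uniformly bounded and have mean zero.

Cover $\Theta\times[-1,1]$ by finitely many small polydiscs with real centres. On each, Taylor polynomials of degree $C\log N$ approximate $k_\theta(o,t)$ within $N^{-2}$, uniformly in $o$. Let $\mathcal F$ be the span of their coefficients, the constant one and the coordinates of $\dot\ell$. Let $\mathcal F^2\supset\mathcal F$ be the span of products of two elements of $\mathcal F$. Then $\dim\mathcal F^2\le C(\log N)^{2d+2}$. Every $r$ and every $r^2$ is within $CN^{-2}$ of $\mathcal F^2$ in supremum norm.

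Expansion in an orthonormal basis gives

$$\mathbb E\sup\{(\mathbb G_Nf)^2:f\in\mathcal F^2,\ \|f\|\le1\}\le\dim\mathcal F^2 .$$

Hence, with probability tending to one,

$$|\mathbb G_Nf|\le a_N\|f\|+N^{-1}\tag{13}$$

for every $f$ within $CN^{-2}$ of $\mathcal F^2$. We work on this event. Part (ii) follows at once.

For (i), the bound $\log(1+r)\le r-cr^2$ and (13) give

$$L_N\le Ca_N\sqrt N\|r\|-cN\|r\|^2+C .$$

So $L_N\ge-a_N^2$ implies $\|r\|\le C\epsilon_N$, where $\epsilon_N=a_N/\sqrt N$. Write $\delta=\theta-\theta^*$ and $\mu=G-G^*$. Compactness and Condition 2(a) force $\delta\to0$ uniformly over such pairs. Then $\|A\mu\|\le\|r\|+C\|\delta\|\to0$ as well. By Taylor's formula and Condition 2(b),

$$r=\delta^\top\dot\ell+A\mu+e,\qquad\|e\|_\infty\le C\|\delta\|\big(\|\delta\|+\|A\mu\|^\kappa\big).\tag{14}$$

Since $\|\delta^\top\dot\ell+A\mu\|\ge\|\delta^\top\tilde\ell\|\ge c\|\delta\|$, we obtain $\|\delta\|+\|A\mu\|\le C\|r\|$. This proves (i).

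On the set in (iii), (14) and Condition 2(b) give

$$\|r\|\le C\epsilon_N,\qquad\|r\|_\infty\le C\epsilon_N^\kappa,\qquad\|e\|_\infty\le C\epsilon_N^{1+\kappa}.$$

The last bound is the second assertion of (iii). Since $a_N^2\epsilon_N^\kappa\to0$, (13) shows that $\sqrt N\,\mathbb G_Nr^2$ and $\sqrt N\,\mathbb G_Ne$ tend to zero. In particular $\sum_ir(O_i)^2=N\|r\|^2+o(1)$. The cubic remainder in $\sum_i\log\{1+r(O_i)\}$ is then $O(a_N^2\epsilon_N^\kappa)$. Therefore

$$L_N=\sqrt N\,\mathbb G_Nr-\tfrac N2\|r\|^2+o(1)=Q_N(h^\top\dot\ell+g)+o(1).\qquad∎$$

**Lemma 6.** *Let $\mathcal E$ be a subset of positive length of a compact interval $\mathcal I$. Fix a complex neighbourhood of $\mathcal I$ and an integer $n$. There are $C$ and $\kappa\in(0,1]$ such that every holomorphic $f$ bounded by one on that neighbourhood satisfies*

$$\max_{l\le n}\sup_{\mathcal I}|f^{(l)}|\le C\|f\|_{L^2(\mathcal E)}^\kappa .$$

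*Proof.* The case $n=0$ is the known propagation of smallness from measurable sets (Vessella, 1999; Apraiz et al., 2014). The general case follows from the Landau–Kolmogorov inequality, since Cauchy's estimate bounds $f^{(n+1)}$ on $\mathcal I$. ∎

## References

Aitkin, M. (1999). A general maximum likelihood analysis of variance components in generalized linear models. *Biometrics* 55.

Apraiz, J., Escauriaza, L., Wang, G. and Zhang, C. (2014). Observability inequalities and measurable sets. *J. Eur. Math. Soc.* 16.

Beckermann, B. and Townsend, A. (2017). On the singular values of matrices with displacement structure. *SIAM J. Matrix Anal. Appl.* 38.

Bradic, J., Claeskens, G. and Gueuning, T. (2017). Fixed effects testing in high-dimensional linear mixed models. arXiv preprint.

Butler, S. M. and Louis, T. A. (1997). Consistency of maximum likelihood estimators in general random effects models for binary data. *Ann. Statist.* 25.

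Byrnes, C. I., Georgiou, T. T. and Lindquist, A. (2001). A generalized entropy criterion for Nevanlinna–Pick interpolation with degree constraint. *IEEE Trans. Automat. Control* 46.

Chamberlain, G. (2010). Binary response models for panel data: identification and information. *Econometrica* 78.

Dano, K., Honoré, B. E. and Weidner, M. (2025). Binary choice logit models with general fixed effects for panel and network data. arXiv:2508.11556.

Davezies, L., D'Haultfœuille, X. and Mugnier, M. (2023). Fixed effects binary choice models with three or more periods. *Quant. Econ.* 14.

Duren, P. L. (1970). *Theory of $H^p$ Spaces*. Academic Press.

Fisher, S. D. and Micchelli, C. A. (1980). The $n$-width of sets of analytic functions. *Duke Math. J.* 47.

Follmann, D. A. and Lambert, D. (1989). Generalizing logistic regression by nonparametric mixing. *J. Amer. Statist. Assoc.* 84.

Ghosal, S. and van der Vaart, A. W. (2001). Entropies and rates of convergence for maximum likelihood and Bayes estimation for mixtures of normal densities. *Ann. Statist.* 29.

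Hahn, J. (1994). The efficiency bound of the mixed proportional hazard model. *Rev. Econ. Stud.* 61.

Heagerty, P. J. and Kurland, B. F. (2001). Misspecified maximum likelihood estimates and generalised linear mixed models. *Biometrika* 88.

Heckman, J. and Singer, B. (1984). A method for minimizing the impact of distributional assumptions in econometric models for duration data. *Econometrica* 52.

Kiefer, J. and Wolfowitz, J. (1956). Consistency of the maximum likelihood estimator in the presence of infinitely many incidental parameters. *Ann. Math. Statist.* 27.

Laird, N. (1978). Nonparametric maximum likelihood estimation of a mixing distribution. *J. Amer. Statist. Assoc.* 73.

Lambert, D. and Tierney, L. (1984). Asymptotic properties of maximum likelihood estimates in the mixed Poisson model. *Ann. Statist.* 12.

Li, S., Cai, T. T. and Li, H. (2022). Inference for high-dimensional linear mixed-effects models: a quasi-likelihood approach. *J. Amer. Statist. Assoc.* 117.

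Lindsay, B., Clogg, C. C. and Grego, J. (1991). Semiparametric estimation in the Rasch model and related exponential response models, including a simple latent class model for item analysis. *J. Amer. Statist. Assoc.* 86.

Litière, S., Alonso, A. and Molenberghs, G. (2007). Type I and type II error under random-effects misspecification in generalized linear mixed models. *Biometrics* 63.

Murphy, S. A. and van der Vaart, A. W. (2000). On profile likelihood. *J. Amer. Statist. Assoc.* 95.

Ridder, G. and Woutersen, T. (2003). The singularity of the information matrix of the mixed proportional hazard model. *Econometrica* 71.

van de Geer, S. (1997). Asymptotic normality in mixture models. *ESAIM Probab. Stat.* 1.

van der Vaart, A. W. (1996). Efficient maximum likelihood estimation in semiparametric mixture models. *Ann. Statist.* 24.

van der Vaart, A. W. (1998). *Asymptotic Statistics*. Cambridge University Press.

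Vessella, S. (1999). A continuous dependence result in the analytic continuation problem. *Forum Math.* 11.

Zhang, D. and Davidian, M. (2001). Linear mixed models with flexible distributions of random effects for longitudinal data. *Biometrics* 57.

Zhou, J. and Zhang, Z. (2026). Oracle power with a learned covariance in high dimensions. arXiv:2604.05055.
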